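\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ED}{ED}

\title{Optimal Point Location: Deterministic Trees and a Matching Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many linear queries are needed to locate an unknown point among $n$ hyperplanes in $\R^d$? Hopkins, Kane, Lovett, and Mahajan (FOCS 2020) gave a randomized linear decision tree of depth $O(d\log^2(d)\log(n))$, with an additional $d^{1+o(1)}$ term when errors are forbidden. We give a \emph{deterministic} tree of depth $O(d\log n)$. We also show that for all $n,d\ge2$ the worst-case depth is $\Theta(\min\{n,d\log n\})$, for deterministic and zero-error trees alike. When $n$ is close to $d$, this exceeds the information-theoretic bound. More generally, every arrangement with $N$ cells has a tree of depth $O(\log N+d\log d)$. As corollaries we obtain trees of optimal depth for 3-SUM, Knapsack, and sorting $X+Y$, and a learner for halfspaces that makes $O(d\log(d/\eps))$ membership queries under any distribution.
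\end{abstract}

\section{Introduction}
Suppose that a set $X$ of $n$ vectors in $\R^d$ is public and a vector $h\in\R^d$ is hidden. We may ask for $\sign\ip{q}{h}$ for any $q\in\R^d$, and we want to know $\sign\ip{x}{h}$ for every $x\in X$. How many questions does this take?

In computational geometry this is \emph{point location}: the vectors of $X$ are the normals of an arrangement of hyperplanes, and we seek the cell containing $h$. In learning theory, $X$ is a data set, $h$ is a linear classifier, and the questions are membership queries. Counting cells shows that $\Omega(d\log(n/d))$ questions can be necessary. Hopkins, Kane, Lovett, and Mahajan~\cite{HKLM} came within a factor of $\log^2 d$ of $d\log n$ using randomization and a small probability of error. Their zero-error algorithm pays a further $d\cdot2^{O(\sqrt{\log d\log\log d})}$ queries in expectation.

In this work we remove the factor $\log^2d$, the additive term, and the randomness. We then prove a matching lower bound for every $n$ and $d$.

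\subsection{Computational and Learning Models}
\subsubsection{Linear Decision Trees}
In a \emph{linear decision tree} (LDT), each internal node holds a vector $q$ and branches on $\sign\ip qh\in\{-,0,+\}$. The tree \emph{solves point location on $X$} if, for every $h$, the leaf reached by $h$ lists $\sign\ip xh$ for all $x\in X$. Its cost is its depth. As in~\cite{HKLM}, queries are arbitrary real vectors and only queries are counted. We make no claim about the time needed to choose them.

\subsubsection{Randomized LDTs}
A randomized LDT $T$ is a distribution over LDTs. It is \emph{reliable} if every tree in its support is correct, and then $\ED(T)$ denotes its expected number of queries on the worst input. It is \emph{$\delta$-reliable} if it errs with probability less than $\delta$ on each input, and then we measure its maximum depth. An upper bound for deterministic trees applies to both models.

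\subsubsection{Active Learning}
An active learner receives unlabeled samples from an unknown distribution on $\R^d$. It may request the binary label of any point under an unknown halfspace $\{x:\ip xh+b\ge0\}$. We write $q(\eps,\delta)$ for the number of requests needed to reach error at most $\eps$ with probability $1-\delta$.

\subsection{Results}
All implied constants are absolute, and $\log$ is base $2$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $X\subset\R^d$ with $|X|=n\ge2$, there is a deterministic LDT of depth $O(d\log n)$ that solves point location on $X$.
\end{theorem}

One can also query the $n$ points directly. The better of these two strategies is optimal throughout the range of parameters.

\begin{theorem}\label{thm:lower}
For all $n,d\ge2$ there is an $n$-point set $X\subset\R^d$ on which every reliable randomized LDT $T$ has
\[
\ED(T)\ge\Omega(\min\{n,d\log n\}).
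\]
\end{theorem}

For example, when $n\approx d\log d$ there are only $2^{O(d\log\log d)}$ cells, yet $\Omega(d\log d)$ queries can be needed. So the counting bound is not always attainable. It is, however, attainable on \emph{every} arrangement up to a constant factor and an additive term of this size.

\begin{theorem}\label{thm:cells}
If the hyperplanes orthogonal to the vectors of $X$ cut $\R^d$ into $N$ open cells, then a deterministic LDT of depth $O(\log N+d\log d)$ solves point location on $X$.
\end{theorem}

Several classical problems on $m$ real numbers are point location in dimension $O(m)$. There are at most $m^k$ hyperplanes for $k$-SUM, $2^m$ for Knapsack (Subset Sum), and $m^4$ for sorting $X+Y$. Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}\label{cor:apps}
There are deterministic LDTs of depth $O(km\log m)$ for $k$-SUM, $O(m^2)$ for Knapsack, and $O(m\log m)$ for sorting $X+Y$.
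\end{corollary}

For constant $k$, all three bounds match the classical lower bounds~\cite{DL78,DL79}. Our last result concerns learning, and its query bound does not depend on $\delta$.

\begin{corollary}\label{cor:active}
For $\eps\le1/2$, halfspaces in $\R^d$ can be actively learned under any distribution with $q(\eps,\delta)\le O(d\log(d/\eps))$.
\end{corollary}

Two boundary cases are not settled here. For $\delta$-reliable trees with constant $\delta$, counting shows that Theorem~\ref{thm:main} is optimal when $n\ge d^{1+\Omega(1)}$, but we do not determine the complexity for $n=d^{1+o(1)}$. Likewise, Corollary~\ref{cor:active} matches the $\Omega(d\log(1/\eps))$ packing bound~\cite{KMT} only when $\eps\le d^{-\Omega(1)}$.

\subsection{Related Work}
\subsubsection{Point Location}
Trees of polynomial depth go back to Meyer auf der Heide~\cite{MadH} for Knapsack and to Meiser~\cite{Meiser} for general arrangements. Improvements by Cardinal, Iacono, and Ooms~\cite{CIO}, Kane, Lovett, and Moran~\cite{KLM18}, and Ezra and Sharir~\cite{ES} brought the depth to $\tilde O(d^2\log n)$. The closest work is~\cite{HKLM}, whose bounds are to our knowledge the best previously known. For the problems of Corollary~\ref{cor:apps}, Kane, Lovett, and Moran~\cite{KLM19} obtained bounds larger by a factor of $\log m$, using queries much more restricted than ours.

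From~\cite{HKLM} we take the idea of measuring margins relative to reference points. We do not use its isotropic transformations or its randomized margin oracle. Charging queries to a shrinking set of candidates is Fredman's technique~\cite{Fredman}, which Chan and Zheng~\cite{CZ} developed for cells of arrangements. Our covering bases are barycentric spanners~\cite{AK}. Our sampling lemma adapts the exponential decay method of~\cite{CS,CF,AMS}. The lower bound is a volume-and-net argument in the style of Gluskin~\cite{Gluskin}, and it counts polytopes by rounding their descriptions, as Rothvo{\ss}~\cite{Rothvoss} does.

\subsubsection{Learning Halfspaces}
Distribution-free learning with membership queries reduces to point location on a sample. In this way~\cite{HKLM} obtained $q(\eps,\delta)\le O(d\log^2(d)\log(d/(\eps\delta)))$. See~\cite{WD,Sharma} for recent discussions of that result and of the power of synthesized queries.

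\paragraph{Paper organization.}
Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:bases} develops the combinatorial tools. Section~\ref{sec:frame} describes the learner's state, and Section~\ref{sec:dominate} its main subroutine. Theorems~\ref{thm:main}, \ref{thm:cells}, and~\ref{thm:lower} are proved in Sections~\ref{sec:ldt}, \ref{sec:cells}, and~\ref{sec:lower}. Section~\ref{sec:binary} treats binary, non-homogeneous classifiers.

\section{Proof Overview}\label{sec:overview}
\subsection{Overall Approach}
Expand $x\in X$ in a basis whose labels are known. This writes $\ip xh$ as a sum of $d$ terms. If we can identify the largest terms and their ratios, we can infer the label of $x$, unless these terms nearly cancel. If they cancel, then $x$ has unusually small margin and should join the basis.

We maintain a system of coordinates, called a \emph{frame}, that is divided into \emph{clusters}. Ratios of margins are known accurately within a cluster and unknown between clusters. We \emph{merge} two clusters when both contribute noticeably to some point. We \emph{pivot} on a point that cancels, making it a new cluster. Every pivot creates one cluster, so merges can be charged to pivots. With a suitable order on $X$, only $O(d\log n)$ pivots occur.

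\subsection{Forecasts}
Finding the dominant cluster of a point by binary search would cost $\log d$ queries. To avoid this, we partition the inputs into $n^{O(d)}$ \emph{types}. Every quantity we measure is nearly constant on the inputs of one type that agree with the answers so far. We forecast the quantity by its median over the remaining types, and two queries either confirm the forecast or eliminate half of the types. Thus only $O(d\log n)$ forecasts can fail in the whole run.

The difficulty is that the frame depends on the history, while the types must be fixed in advance. Two facts overcome it. First, good bases for \emph{all} prefixes of $X$ can be chosen together from only $n^{O(d)}$ possibilities, rather than $n^{O(d)}$ for each prefix (Lemma~\ref{lem:rules}). Second, every frame we build is well conditioned with respect to one of these bases (Lemma~\ref{lem:steady}).

\subsection{Verification in Groups}
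Reference margins are positive, so their sums do not cancel. One query can therefore certify that a cluster dominates many points at once. Some cluster is forecast to dominate a $1/d$ fraction of the remaining points, so $O(d)$ such tests dispose of a constant fraction, and $O(\log n)$ phases suffice.

\section{Covering Bases}\label{sec:bases}
In Sections~\ref{sec:bases}--\ref{sec:ldt} we assume that $X=\{x_1,\dots,x_n\}$ spans $\R^d$, that $0\notin X$, and that $n\ge100$. This loses nothing, since we can pass to the span and query small sets directly. We identify points with their indices, and a \emph{basis} is a subset of $X$ that is a basis of $\R^d$. Until Section~\ref{sec:degenerate} the input lies in
\[
\Omega=\{h:\ip{x_i}h\ne0\text{ for all }i\}.
\]
For $h\in\Omega$ put $y_i=|\ip{x_i}h|$ and $z_i=x_i/\ip{x_i}h$. For a basis $B$, let $[x]^B_j$ be the coordinates of $x$ in $(z_j)_{j\in B}$. For fixed $x$, the coordinate $[x]^B_j$ is a constant multiple of $\ip{x_j}h$. Since $\ip{z_i}{h}=1$ for all $i$, we have $\sum_j[z_i]^B_j=1$, and so
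\begin{equation}\label{eq:top}
\max_{j\in B}|[z_i]^B_j|\ge1/d.
\end{equation}

\begin{definition}[Covering]
A basis $B$ \emph{covers} $i$ at $h$ if $|[z_i]^B_j|\le2$ for all $j\in B$.
\end{definition}

Any $m$ linear forms on $\R^d$ have at most $(2m+1)^d$ sign patterns. We use this standard bound in the following form.
\begin{quote}
$(\ast)$\quad Any $n^{O(1)}$ fixed comparisons between absolute values of linear forms in $h$ have $n^{O(d)}$ joint outcomes.
\end{quote}

\subsection{Choosing Many Bases at Once}
An \emph{$m$-rule} is an ordered list of $m$-tuples of bases. Given sets $S_1,\dots,S_m\subseteq[n]$, it \emph{selects} the first tuple $(B_1,\dots,B_m)$ on the list with $B_t\subseteq S_t$ for all $t$, if there is one.

\begin{lemma}\label{lem:rules}
For each $m\le n$ there is a family of $n^{O(d)}$ $m$-rules with the following property. For all spanning sets $S_1,\dots,S_m$ and all $h\in\Omega$, some rule of the family selects a tuple in which each $B_t$ covers all of $S_t$ at $h$.
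\end{lemma}
\begin{proof}
Write $\det B=|\det(x_j)_{j\in B}|$ and $v(B)=\det B/\prod_{j\in B}y_j$. By Cramer's rule, $|[z_i]^B_j|=v(B-j+i)/v(B)$ for $i\notin B$.

We first describe all the $y_i$ in terms of $d$ of them. Let $A$ be a basis maximizing $v$ at $h$. Let $\pi(i)\in A$ be the first index maximizing $|[z_i]^A_j|$. By~\eqref{eq:top} this maximum lies in $[1/d,1]$, and it equals $c_iy_{\pi(i)}/y_i$ for a constant $c_i$ determined by $A$, $i$, and $\pi(i)$. Multiplying $c_i$ by the least suitable power $2^{l/d}$, with $0\le l\le\lceil d\log d\rceil$, gives a number $a_i$ with
\[
y_i\le a_iy_{\pi(i)}\le2^{1/d}y_i.
\]
There are at most $n^d$ choices of $A$. By $(\ast)$, only $n^{O(d)}$ triples $(A,\pi,a)$ arise as $h$ varies.

The \emph{profile} of a tuple $(B_1,\dots,B_m)$ is the vector $M\in\{0,\dots,md\}^A$ in which $M_j$ counts the pairs $(t,i)$ with $i\in B_t$ and $\pi(i)=j$. For each $(A,\pi,a)$ and each $M$ we form one rule. It lists the tuples of profile $M$ in decreasing order of
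\[
\omega(B_1,\dots,B_m)=\prod_t\frac{\det B_t}{\prod_{i\in B_t}a_i},
\]
with ties broken in a fixed way. This gives $n^{O(d)}(md+1)^d=n^{O(d)}$ rules.

Fix $h$, its triple $(A,\pi,a)$, and the sets $S_t$. Put $v'(B)=\det B/\prod_{i\in B}a_iy_{\pi(i)}$, so that $v/2\le v'\le v$. A tuple of profile $M$ satisfies
\[
\prod_tv'(B_t)=\omega(B_1,\dots,B_m)\prod_{j\in A}y_j^{-M_j}.
\]
Let $M$ be the profile of a tuple maximizing the left side subject to $B_t\subseteq S_t$. The rule for $M$ then also selects a maximizer. Each $B_t$ in a maximizer maximizes $v'$ within $S_t$. Hence it maximizes $v$ within $S_t$ up to a factor of $2$, and Cramer's rule shows that it covers $S_t$.
\end{proof}

\subsection{Ordering the Points}
Fix a basis $R_0$ and let $L=\lceil\log n\rceil$. Points of $R_0$ have level $0$. We will give each other point a level $\ell(i)\in[L]$, and we write $R_k=\{i:\ell(i)\le k\}$. The next lemma provides one choice of levels that works for all inputs.

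\begin{lemma}\label{lem:levels}
The levels can be chosen so that:
\begin{enumerate}
\item $\sum_{i\notin R_0}4^{1-\ell(i)}\le16$.
\item For every $h\in\Omega$ there are bases $A_k\subseteq R_k$, for $1\le k<L$, such that the sets $V_k$ of points not covered by $A_k$ at $h$ satisfy
\[
\sum_{k=1}^{L-1}\sum_{i\in V_k}4^{k-\ell(i)}\le O(d\log n).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Draw the levels independently with $\Pr[\ell(i)\le j]=2^{j-L}$ for $j\in[L]$. The first sum has expectation at most $n\sum_{j\ge1}2^{j-L}4^{1-j}\le4$, so property 1 holds with probability at least $3/4$.

We compare this distribution with a second one, $\Pr'$. Under $\Pr'$ the levels are again independent, each value in $[L]$ has half its original probability, and the value $L+1$ has probability $1/2$. For $2\le l\le L+1$,
\[
\Pr[\ell(i)\ge l]=1-2^{l-1-L},\qquad{\Pr}'[\ell(i)\ge l]=1-2^{l-2-L}.
\]

A \emph{configuration} $\chi$ consists of an $(L-1)$-rule from Lemma~\ref{lem:rules}, a tuple of bases $(A_k)$, and the sequence $(V_k)$ of sets that these bases fail to cover at some $h\in\Omega$. It is \emph{present} if the rule selects $(A_k)$ from $(R_1,\dots,R_{L-1})$ and $V_k\cap R_k=\emptyset$ for all $k$. Whatever the levels, at most $n^{O(d)}$ configurations are present: the rule determines $(A_k)$, and $(\ast)$ counts the sequences $(V_k)$. By Lemma~\ref{lem:rules}, every $h$ gives rise to a present configuration.

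For $i\in V=\bigcup_kV_k$, let $k(i)$ be the largest $k$ with $i\in V_k$. Put $F_\chi=\sum_{i\in V}4^{k(i)-\ell(i)}$. The sum in property 2 is at most $\frac43F_\chi$.

\begin{claim}\label{claim:decay}
$\E\big[1_{\chi\text{ present}}\cdot e^{F_\chi/2}\big]\le3^{dL}\,{\Pr}'[\chi\text{ present}]$.
\end{claim}
\begin{proof}
We may assume $V\cap R_0=\emptyset$, since otherwise $\chi$ is never present. We pass from $\Pr$ to $\Pr'$ one point at a time, removing that point's factor from $e^{F_\chi/2}$ as we go. Presence forces $\ell(i)>k(i)$ for $i\in V$. So each of the at most $dL$ points of $\bigcup_kA_k\setminus R_0$ costs a factor of at most $2e^{1/8}\le3$.

Consider any other point $i\notin R_0$, with all remaining levels fixed. Raising $\ell(i)$ shrinks the sets $R_k$ without removing any element of the $A_k$, so it preserves presence. Presence is therefore an event of the form $\ell(i)\ge l$. If $i\notin V$, this event is at least as likely under $\Pr'$. If $i\in V$, then $l\ge k(i)+1\ge2$. There is nothing to prove when $l>L$. Otherwise, using $e^s\le1+2s$ on $[0,1]$,
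\begin{align*}
\E\big[1_{\ell(i)\ge l}\cdot e^{4^{k(i)-\ell(i)}/2}\big]
&\le1-2^{l-1-L}+\sum_{j\ge l}2^{j-1-L}4^{l-1-j}\\
&=1-2^{l-2-L}={\Pr}'[\ell(i)\ge l].\qedhere
\end{align*}
\end{proof}

Summing the claim over $\chi$ gives $\E\sum_{\chi\text{ present}}e^{F_\chi/2}\le3^{dL}n^{O(d)}=n^{O(d)}$. By Markov's inequality, with probability at least $3/4$ every present configuration has $F_\chi\le O(d\log n)$. Both properties thus hold with positive probability.
\end{proof}

We fix such levels and renumber the points in order of level. Now $R_0=[d]$, and every $R_k$ is a prefix of $[n]$.

\subsection{Types}
Put $\eta=n^{-34}$.

\begin{lemma}\label{lem:types}
There is a partition of $\Omega$ into $n^{O(d)}$ sets, called \emph{types}. Each type $\tau$ comes with a partition of $[n]$ into \emph{classes}, bases $B_t\subseteq[t]$ for $d\le t\le n$, and a class $c(i,t)$ for each $i$ and $t$. For all $h,h'\in\tau$:
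\begin{enumerate}
\item If $r$ and $s$ lie in one class, the values of $y_r/y_s$ at $h$ and $h'$ differ by a factor of at most $e^\eta$.
\item $B_t$ covers $[t]$ at $h$.
\item $|[x_i]^{B_t}_j|\le\eta\max_{j'}|[x_i]^{B_t}_{j'}|$ at $h$ for all $j\in B_t\setminus c(i,t)$.
\item If $i\le t$, then $i\in c(i,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:rules} to the sets $[d],\dots,[n]$. Assign to each $h$ one rule that works for it, and let $(B_t)$ be the selected tuple. This gives property 2.

For each $i$ and $t$, form a list of $d+1$ numbers: $y_i$, attached to the index $i$, and $|[x_i]^{B_t}_j|$, attached to the index $j\in B_t$. Each number is a constant multiple of $y_r$, where $r$ is its index. For any two numbers $a,b$ in one list, compare $a$ with $e^{l\eta/n}b$ for all integers $|l|\le n^{37}$. A type consists of the inputs with a given rule and given outcomes of these comparisons. By $(\ast)$ there are $n^{O(d)}$ types.

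Link two indices if they are attached to nonzero numbers in one list whose ratio lies in $[e^{-n^2},e^{n^2}]$. This depends only on the type. If $r$ and $s$ are linked, then $y_r/y_s$ varies by a factor of at most $e^{\eta/n}$ on the type. The classes are the connected components of the links, which gives property 1.

Let $c(i,t)$ be the class of the first $j$ maximizing $|[x_i]^{B_t}_j|$. Since $\eta\ge e^{-n^2}$, property 3 follows. If $i\le t$, this maximum lies in $[y_i/d,2y_i]$ by~\eqref{eq:top} and property 2, which gives property 4.
\end{proof}

\section{The Frame}\label{sec:frame}
Our learner asks binary questions of the form ``is $\ip qh\ge0$?''. Let $K\subseteq\Omega$ be the set of inputs consistent with the answers so far. A type is \emph{live} if it meets $K$. An object is \emph{known} if it depends only on these answers. All norms are Euclidean.

\subsection{State and Invariants}
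\begin{definition}[Frame]
A frame consists of the following known data.
\begin{enumerate}
\item A set $I\subseteq[n]$ of \emph{anchors}, and for each $r\in I$ a multiple $\tilde x_r$ of $x_r$ with $\ip{\tilde x_r}h>0$ on $K$.
\item A partition of $I$ into \emph{clusters}, each with a distinguished \emph{root}. If $r$ is the root of $C$, we write $\lambda_C=\ip{\tilde x_r}h$.
\item Subspaces $E_C\subseteq\R^C$ such that $\beta\mapsto\sum_r\beta_r\tilde x_r$ is a bijection from $E=\bigoplus_CE_C\subseteq\R^I$ onto $\R^d$.
\end{enumerate}
\end{definition}

Let $\beta(x)\in E$ be the preimage of $x$, with blocks $\beta_C(x)$. For $h\in K$ define
\[
\Gamma(x)=\big(\lambda_C\beta_C(x)\big)_C\in E,\qquad\kappa_r=\ip{\tilde x_r}h/\lambda_C\quad(r\in C).
\]
Thus $\beta$ is known, while $\Gamma$ and $\kappa$ depend on $h$. The map $\Gamma:\R^d\to E$ is a linear bijection, and
\begin{equation}\label{eq:gamma}
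x=\sum_{r\in I}\Gamma(x)_r\,\kappa_rz_r,\qquad\ip xh=\ip{\kappa}{\Gamma(x)}.
\end{equation}

The learner also keeps a growing set of \emph{resolved} points. Each has a known label and a known \emph{estimate} $g_i\in E$. The frame changes only by merges and pivots, which we call \emph{updates}. A pivot adds a new anchor as a singleton cluster and a merge joins two clusters, so there are at most $2n$ updates. The following invariants hold for every $h\in K$.
\begin{enumerate}[label=(I\arabic*)]
\item $|\ln\kappa_r|\le(|C|-1)n^{-11}$ for every $r\in C$.
\item For each live type, every cluster lies within one class.
\item After $m$ updates, every resolved $i$ has $\norm{g_i}\le n^3$ and $\norm{\Gamma(z_i)-g_i}\le\frac12+4mn^{-5}$.
\item If $t$ is largest such that all of $[t]$ is resolved, then $I\subseteq[t]$.
\end{enumerate}
In particular $\kappa_r\le2$, and every resolved $i$ has $\norm{\Gamma(z_i)-g_i}\le1$ and $\norm{\Gamma(z_i)}\le2n^3$.

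To start, we query the labels of $x_1,\dots,x_d$. These points become singleton clusters with $\tilde x_r=\pm x_r$ and $E_{\{r\}}=\R$. They are resolved with $g_r=e_r=\Gamma(z_r)$.

Each update, from $(E,\Gamma)$ to $(E',\Gamma')$, will come with a known linear map $T:E\to E'$ of norm at most $1$ such that
\begin{equation}\label{eq:update}
\norm{\Gamma'(x)-T\Gamma(x)}\le2n^{-8}\norm{\Gamma(x)}\qquad\text{for all }x\in\R^d,\ h\in K.
\end{equation}
We then replace every estimate $g_i$ by $Tg_i$. The error of $g_i$ grows by at most $2n^{-8}\cdot2n^3=4n^{-5}$, so (I3) is preserved. Existing estimates are never changed in any other way. Hence \emph{their norms never increase, and linear relations among them persist}.

\subsection{Merging}
Suppose that clusters $C$ and $C'$ lie in a common class of each live type, and that we know $\mu>0$ with
\begin{equation}\label{eq:merge}
|\ln(\mu\lambda_{C'}/\lambda_C)|\le n^{-11}\quad\text{on }K.
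\end{equation}
To \emph{merge} them, multiply $\tilde x_r$ by $\mu$ for each $r\in C'$. Then form the cluster $C\cup C'$, with the root of $C$ and the subspace $E_C\oplus E_{C'}$.

For $r\in C'$, this multiplies $\kappa_r$ by $\mu\lambda_{C'}/\lambda_C$ and divides the $r$th coordinate of $\Gamma$ by the same number. Nothing else changes. So~\eqref{eq:update} holds with $T$ the identity, and all invariants are preserved.

\subsection{Inference and Pivoting}
\begin{definition}[Domination]
A cluster $C$ \emph{dominates} $i$ if, throughout $K$,
\[
\sum_{C'\ne C}\lambda_{C'}\norm{\beta_{C'}(x_i)}\le n^{-9}\lambda_C\norm{\beta_C(x_i)}.
\]
In this case we put $u=\beta_C(x_i)/\norm{\beta_C(x_i)}\in E_C$ and $\hat s_i=\sum_{r\in C}u_r$. Both are known.
\end{definition}

\begin{lemma}[Inference]\label{lem:infer}
Suppose that $C$ dominates $i$. For each $h\in K$ there are $w\in E$ and $s\ne0$ such that
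\[
\Gamma(z_i)=\frac{u+w}{s},\qquad w_C=0,\qquad\norm w\le n^{-9},\qquad|s-\hat s_i|\le n^{-8},
\]
and $s$ has the sign of $\ip{x_i}h$. Moreover:
\begin{enumerate}
\item If $|\hat s_i|\ge n^{-3}$, we may resolve $i$ with label $\sign(\hat s_i)$ and estimate $g_i=u/\hat s_i$.
\item If $|\hat s_i|<n^{-3}$, then $\norm{\Gamma(z_i)}\ge n^3/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By domination, $\Gamma(x_i)=\lambda_C\norm{\beta_C(x_i)}(u+w)$ with $w$ as stated. Put $s=\ip\kappa{u+w}$. By~\eqref{eq:gamma}, $\ip{x_i}h=\lambda_C\norm{\beta_C(x_i)}s$, which gives the sign of $s$ and the formula for $\Gamma(z_i)$. By (I1), $|\kappa_r-1|\le2n^{-10}$, so
\[
|s-\hat s_i|\le2\sqrt n\,n^{-10}+2\sqrt n\,n^{-9}\le n^{-8}.
\]
In the first case, $s$ has the sign of $\hat s_i$ and $|s|\ge n^{-3}/2$. Then $\norm{g_i}\le n^3$ and $\norm{\Gamma(z_i)-g_i}\le2n^{-6}+2n^{-2}\le\frac12$. In the second case, $|s|\le2n^{-3}$ and $\norm{u+w}\ge1$.
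\end{proof}

Now suppose that $C$ dominates $i\notin I$, that $|\hat s_i|<1$, and that all points before $i$ are resolved. To \emph{pivot} on $i$, query its label and add the cluster $\{i\}$, with $\tilde x_i=\pm x_i$ and $E_{\{i\}}=\R$. Replace $E_C$ by $E_C\cap u^\perp$. After updating the existing estimates, resolve $i$ with $g_i=e_i$ if it was unresolved.

\begin{lemma}[Pivot]\label{lem:pivot}
A pivot yields a frame with $\Gamma'(z_i)=e_i$ and preserves the invariants.
\end{lemma}
\begin{proof}
Since $\beta(x_i)\notin u^\perp$, the vector $x_i$ completes the image of $E\cap u^\perp$ to all of $\R^d$. So we have a frame, and $\Gamma'(z_i)=e_i$ by definition. Also, $\Gamma'(x)=\Gamma(x)$ whenever $\Gamma(x)\perp u$.

For arbitrary $x$, put $v=\Gamma(x)$ and $x'=x-s\ip vuz_i$. By Lemma~\ref{lem:infer}, $\Gamma(x')=v-\ip vu(u+w)$, which is orthogonal to $u$. Hence
\[
\Gamma'(x)=v-\ip vu(u+w)+s\ip vue_i.
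\]
Take $Tv=v-\ip vuu+\hat s_i\ip vue_i$. This map has norm at most $1$ because $|\hat s_i|<1$. The difference $\Gamma'(x)-Tv=\ip vu((s-\hat s_i)e_i-w)$ satisfies~\eqref{eq:update}, so (I3) is preserved. The other invariants are immediate.
\end{proof}

\section{Finding a Dominating Cluster}\label{sec:dominate}
This section builds our main subroutine.

\begin{lemma}[\textsc{Dominate}]\label{lem:dominate}
There is a procedure \textsc{Dominate} that takes a nonempty set $P\subseteq[n]$ with positive weights and makes a sequence of \emph{attempts}. Each attempt uses at most $8$ queries, preserves the invariants, and does one of the following:
\begin{enumerate}
\item It eliminates at least half of the live types.
\item It merges two clusters.
\item It returns a set $S\subseteq P$ that has at least $1/d$ of the weight of $P$, together with a cluster that dominates every point of $S$.
\end{enumerate}
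\end{lemma}

\subsection{Steady Quantities}
The \emph{share} of a cluster $C$ in a point $i$ is
\[
p_C(i)=\frac{\lambda_C\norm{\beta_C(x_i)}}{\sum_{C'}\lambda_{C'}\norm{\beta_{C'}(x_i)}}.
\]
Put $\sigma=n^{-25}$. Let $\phi$ be a ratio of known linear forms in $h$, whose denominator is a nonzero nonnegative combination of the $\lambda_C$. We call $\phi$ \emph{steady} if $\bar\phi=\min(\phi,1)$ varies by at most $\sigma$ on $\tau\cap K$ for every live type $\tau$.

\begin{lemma}\label{lem:steady}
Assume the invariants, and let $t$ be as in (I4).
\begin{enumerate}
\item For every live type $\tau$, every $h\in\tau\cap K$, and every $i$, the clusters outside the class $c(i,t)$ have total share at most $n^{-27}$ in $i$.
\item For every $i$ and every set $\mathcal J$ of clusters, $\sum_{C\in\mathcal J}p_C(i)$ is steady.
\item If $\beta_C(x_i)\ne0$ for all $i\in S$, then $\sum_{i\in S}(1/p_C(i)-1)$ is steady.
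\end{enumerate}
\end{lemma}
\begin{proof}
Write $c=c(i,t)$, and let $[\cdot]_j$ denote coordinates with respect to the basis $B_t$ of $\tau$. By (I4) and Lemma~\ref{lem:types}, every anchor $r$ has $|[z_r]_j|\le2$ for all $j$. It has $|[z_r]_j|\le2\eta$ when $r$ and $j$ lie in different classes.

Let $v=\Gamma(x_i)$. By (I2) we can write $v=v'+v''$ with $v',v''\in E$, where $v'$ is supported on the clusters inside $c$ and $v''$ on the others. Put $x'=\Gamma^{-1}v'$ and $x''=\Gamma^{-1}v''$. Expanding by~\eqref{eq:gamma}, we get
\[
|[x_i]_j|\le4n\norm v\ \ (\text{all }j),\qquad
|[x'']_j|\le4n\eta\norm v\ \ (j\in c),\qquad
|[x']_j|\le4n\eta\norm v\ \ (j\notin c).
\]
For $j\notin c$, property 3 of Lemma~\ref{lem:types} improves the first bound to $|[x_i]_j|\le4n\eta\norm v$. Since $x''=x_i-x'$, it follows that $|[x'']_j|\le8n\eta\norm v$ for every $j\in B_t$. All points of $B_t$ are resolved, so
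\[
\norm{v''}=\Big\|\sum_{j\in B_t}[x'']_j\,\Gamma(z_j)\Big\|\le d\cdot8n\eta\norm v\cdot2n^3\le16n^5\eta\norm v.
\]
The total share outside $c$ is at most $n\norm{v''}/\norm v\le n^{-27}$. This proves part 1.

Deleting the clusters outside $c$ from both the numerator and the denominator therefore changes $\sum_{C\in\mathcal J}p_C(i)$ by at most $n^{-27}$. The ratios $\lambda_C/\lambda_{C'}$ of the remaining clusters vary by a factor of at most $e^\eta$ on $\tau$. So the original sum varies by at most $2n^{-27}+2\eta\le3n^{-27}$ on $\tau\cap K$, which proves part 2.

The sum in part 3 is a ratio of linear forms with denominator $\lambda_C$. Take $h,h'\in\tau\cap K$. If the sum is at least $1$ at both, there is nothing to prove, so suppose that it is less than $1$ at $h$. Then each $p_C(i)$ exceeds $1/2$ at $h$, and hence exceeds $1/3$ at $h'$. Each summand changes by at most $6\cdot3n^{-27}$, and the sum by at most $18n^{-26}\le\sigma$.
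\end{proof}

\subsection{Forecasts}
At the start of an attempt, choose a point $h_\tau\in\tau\cap K$ for each live type $\tau$. The \emph{forecast} $\hat\phi$ of a steady quantity $\phi$ is the lower median of the values $\bar\phi(h_\tau)$. Forecasts cost no queries, and they are monotone in $\phi$.

To \emph{check} $\phi$, ask whether $\phi\ge\hat\phi-\frac32\sigma$. If $\hat\phi+\sigma<1$, also ask whether $\phi\ge\hat\phi+\frac32\sigma$. Both are linear queries, because the denominator of $\phi$ is positive on $K$. There are two possible results.
\begin{itemize}
\item The check \emph{passes}: we learn that $|\bar\phi-\hat\phi|\le2\sigma$.
\item The check \emph{fails}: we learn that $\bar\phi<\hat\phi-\sigma$, or we learn that $\bar\phi>\hat\phi+\sigma$.
\end{itemize}
If $\bar\phi>\hat\phi+\sigma$, then by steadiness every type with $\bar\phi(h_\tau)\le\hat\phi$ ceases to be live. The other case is symmetric. So a failed check eliminates at least half of the types that were live at the start of the attempt.

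\subsection{The Procedure}
\begin{proof}[Proof of Lemma~\ref{lem:dominate}]
We describe one attempt. It ends with outcome 1 as soon as a check fails.

Let $C_1,\dots,C_m$ be the clusters with $E_C\ne0$, so that $m\le d$. For $i\in P$, put $G_a(i)=p_{C_1}(i)+\dots+p_{C_a}(i)$ and $\hat p_a(i)=\hat G_a(i)-\hat G_{a-1}(i)$. The numbers $\hat p_a(i)$ are nonnegative and sum to $1$ over $a$. To \emph{confirm} $\hat p_a(i)$ is to check $G_a(i)$ and $G_{a-1}(i)$. If both checks pass, then $|p_{C_a}(i)-\hat p_a(i)|\le4\sigma$.

\paragraph{Case 1: some $i\in P$ has $\hat p_a(i),\hat p_b(i)\ge n^{-13}$ with $a\ne b$.}
Confirm both numbers. We then know each of the two shares with relative error at most $4n^{-12}$. Their ratio is a known multiple of $\lambda_{C_a}/\lambda_{C_b}$, so we obtain $\mu$ as in~\eqref{eq:merge}. Both shares exceed $n^{-27}$ on $K$. By part 1 of Lemma~\ref{lem:steady}, the two clusters lie in a common class of each live type. Merge them.

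\paragraph{Case 2: there is no such point.}
Every $i\in P$ then has an index $a$ with $\hat p_a(i)\ge1-n^{-12}$. Choose $a$ so that the set $S=\{i_1,\dots,i_k\}$ of points with this index has at least $1/d$ of the weight. Each $i\in S$ has $\beta_{C_a}(x_i)\ne0$, since otherwise $\hat p_a(i)=0$. Put
\[
\phi_j=1/p_{C_a}(i_j)-1,\qquad\Phi_j=\phi_1+\dots+\phi_j,\qquad\Phi_0=0.
\]
The $\Phi_j$ are steady by Lemma~\ref{lem:steady}.

If $\hat\Phi_k\le n^{-10}$, check $\Phi_k$. When the check passes, every $\phi_j$ is at most $n^{-9}$. This says that $C_a$ dominates all of $S$, and we return $S$.

Otherwise $\hat\Phi_j-\hat\Phi_{j-1}>n^{-11}$ for some $j$. Check $\Phi_j$ and $\Phi_{j-1}$, and confirm $\hat p_a(i_j)$. If the first two checks pass, then $\phi_j\ge\bar\Phi_j-\bar\Phi_{j-1}\ge n^{-11}-4\sigma$. If the last two pass, then $p_{C_a}(i_j)\ge1-2n^{-12}$, so $\phi_j\le4n^{-12}$. These bounds are incompatible, so one of the checks fails.

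In every case we make at most four checks.
\end{proof}

\section{Deterministic LDT: Amortization}\label{sec:ldt}
We now assemble the learner. It first handles inputs in $\Omega$.

\begin{proposition}\label{prop:generic}
There is a binary decision tree of depth $O(d\log n)$, with questions of the form ``is $\ip qh\ge0$?'', that labels $X$ correctly for every $h\in\Omega$.
\end{proposition}

\subsection{The Learner}
The operation \textsc{Absorb}$(i)$ is applied only when all points before $i$ are resolved. If $i$ is an anchor, it does nothing. Otherwise it calls \textsc{Dominate}$(\{i\})$. If $|\hat s_i|<1$, it pivots on $i$. If $|\hat s_i|\ge1$ and $i$ is unresolved, it resolves $i$ by Lemma~\ref{lem:infer}.

After either alternative, $i$ is resolved and $\norm{\Gamma(z_i)}\le2$, by Lemmas~\ref{lem:infer} and~\ref{lem:pivot}. Hence $\norm{g_i}\le3$. Norms of estimates never increase, and the initial anchors have $\norm{g_r}\le1$. So from the moment a point is absorbed,
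\begin{equation}\label{eq:absorbed}
\norm{g_i}\le3.
\end{equation}

\paragraph{Algorithm \textsc{Locate}.} Initialize the frame. For each phase $k=1,\dots,L$:
\begin{enumerate}
\item While $R_k$ has an unresolved point, absorb the first one. If $k=L$, output the labels and stop.
\item Choose $J\subseteq R_k$ so that $(g_j)_{j\in J}$ is a basis of maximum volume for the span of $\{g_r:r\in R_k\}$. Absorb each point of $J$.
\item Let $P$ be the set of unresolved points, with weights $4^{k-\ell(i)}$. Repeat $3d$ times, or until $P$ is empty: call \textsc{Dominate}$(P)$ to get $S$, resolve each $i\in S$ with $|\hat s_i|\ge n^{-3}$, and remove all of $S$ from $P$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
The invariants hold throughout and $R_L=[n]$, so the output is correct. We count the queries for a fixed input $h\in\Omega$. Let $A_k$ and $V_k$ be given by Lemma~\ref{lem:levels} for this $h$.

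\begin{claim}\label{claim:aside}
A point removed from $P$ in phase $k$ without being resolved lies in $V_k$.
\end{claim}
\begin{proof}
In step 2 we have $|J|\le\dim E=d$. By Cramer's rule, each $g_r$ with $r\in R_k$ is a combination of the $g_j$, $j\in J$, with coefficients in $[-1,1]$. These relations persist. By~\eqref{eq:absorbed}, throughout step 3 every $r\in R_k$ has $\norm{g_r}\le3d$, and hence $\norm{\Gamma(z_r)}\le4d$.

If $A_k\subseteq R_k$ covers $i$, then $\norm{\Gamma(z_i)}\le2d\cdot4d<n^3/2$. By part 2 of Lemma~\ref{lem:infer}, such a point is resolved when it is removed.
\end{proof}

Let $W_k$ be the sum of $4^{k-\ell(i)}$ over the points that are unresolved at the start of phase $k$. Step 1 absorbs only points of level $k$, so it absorbs at most $W_k$ points. At the end of step 3, the weight left in $P$ is at most $(1-1/d)^{3d}W_k\le W_k/8$. Weights are multiplied by $4$ in the next phase, so Claim~\ref{claim:aside} gives
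\[
W_{k+1}\le\frac{W_k}2+4\sum_{i\in V_k}4^{k-\ell(i)}.
\]
Summing over $k$ and applying both parts of Lemma~\ref{lem:levels}, we obtain $\sum_kW_k\le O(d\log n)$.

Steps 2 and 3 make at most $4d$ calls to \textsc{Dominate} per phase. So the whole run has $O(d\log n)$ calls to \textsc{Dominate} and $O(d\log n)$ pivots. It remains to count the attempts of Lemma~\ref{lem:dominate}.
\begin{itemize}
\item There are $n^{O(d)}$ types, and the type of $h$ is always live. So outcome 1 occurs $O(d\log n)$ times.
\item Only $d+O(d\log n)$ singleton clusters are ever created. So outcome 2 occurs $O(d\log n)$ times.
\item Outcome 3 occurs once per call.
\end{itemize}
Each attempt costs at most $8$ queries, each pivot costs one, and initialization costs $d$.
\end{proof}

\subsection{Degenerate Inputs}\label{sec:degenerate}
\begin{lemma}\label{lem:perturb}
Suppose that a binary tree of depth $D$ labels $X$ correctly for every $h$ outside a finite union of hyperplanes. Then an LDT of depth $2D$ solves point location on $X$.
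\end{lemma}
\begin{proof}
Fix a vector $v$ that lies on none of these hyperplanes and is orthogonal to no point of $X$ and no nonzero query. For any $h$ and all sufficiently small $\zeta>0$, the tree is correct on both $h+\zeta v$ and $h-\zeta v$. The sign of $\ip q{h\pm\zeta v}$ is that of $\ip qh$ when this is nonzero, and that of $\pm\ip qv$ otherwise. So we can simulate both runs. If they give $x$ the same label, this is its label at $h$. If they disagree, its label is $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Proposition~\ref{prop:generic} and Lemma~\ref{lem:perturb}.
\end{proof}

\section{Arrangements with Few Cells}\label{sec:cells}
We prove Theorem~\ref{thm:cells}. We may assume that $X$ spans $\R^d$, that $d\ge2$, and that $X$ has no zero or parallel vectors. By Lemma~\ref{lem:perturb}, we may ignore inputs on finitely many hyperplanes.

\subsection{Labeling Almost All of the Weight}
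We use two known facts. Polytopes in $\R^d$ with at most $k$ vertices have VC-dimension $O(d^2k\log k)$~\cite{Kupavskii}. A weighted finite set system of VC-dimension $v$ has a \emph{$\gamma$-net} of size $O((v/\gamma)\log(1/\gamma))$ for $\gamma\le 1/2$, that is, a set meeting every range with at least a $\gamma$ fraction of the weight~\cite{Matousek}.

\begin{lemma}\label{lem:cut}
Let $X'\subseteq X$ be a weighted set of rank $r\ge1$. With $O(r\log d)$ queries we can determine the labels of all but a $d^{-2}$ fraction of the weight of $X'$.
\end{lemma}
\begin{proof}
Let $m=C_1d^6$ for a large constant $C_1$. By Proposition~\ref{prop:generic}, every subset of $X'$ with at most $m$ points has a tree of depth $D=O(r\log m)$. Consider the ranges $X'\setminus(Q\cup-Q)$, where $Q$ is a convex cone with at most $D$ generators. On a finite set, such a cone has the same trace as a polytope with at most $D+1$ vertices. So these ranges have VC-dimension $O(d^2D\log D)$. They have a $d^{-2}$-net $Y$ of size $O(d^5\log^3m)$, which is at most $m$ when $C_1$ is large.

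Run the tree for $Y$ on an input that lies on no query hyperplane. The answers confine it to a nonempty open cone $\{h:\ip{q_j}h>0\text{ for all }j\}$. Let $Q$ be generated by the $q_j$. By Farkas' lemma, a point has constant sign on this open cone exactly when it lies in $Q\cup-Q$. Thus $Y\subseteq Q\cup-Q$. The undetermined points form a range that misses $Y$, so they have less than a $d^{-2}$ fraction of the weight.
\end{proof}

\subsection{Counting Bases}
For $X'\subseteq X$ and $l\in[d]$, let $\nu_l(X')$ be the minimum of $|X'\setminus W|$ over subspaces $W$ of dimension $l-1$. This is positive exactly when $X'$ has rank at least $l$.

\begin{lemma}\label{lem:nbc}
$\prod_{l=1}^d\nu_l(X)\le d!\,N^2$.
\end{lemma}
\begin{proof}
Choosing vectors one at a time shows that the left side is at most the number of ordered bases $(b_1,\dots,b_d)$. Each ordered basis determines a flag $F_l=X\cap\operatorname{span}(b_1,\dots,b_l)$. We show that each flag comes from at most $N$ ordered bases, and that there are at most $d!\,N$ flags.

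Given a total order on $X$, a \emph{broken circuit} is a minimal dependent set with its least element removed. For every order, exactly $N$ subsets of $X$ contain no broken circuit. This follows from the theorems of Zaslavsky and Whitney; see~\cite{Stanley}.

Suppose that an ordered basis contains the broken circuit $Z\setminus\{e\}$. Let $l$ be the largest index with $b_l\in Z$. Then $e\in F_l\setminus F_{l-1}$, since otherwise $b_l$ would lie in the span of $F_{l-1}$. As there are no parallel vectors, $Z$ also contains some $b_j$ with $j<l$. The element $e$ precedes both $b_j$ and $b_l$.

Given a flag, order $X$ so that each $F_{l-1}$ precedes $F_l\setminus F_{l-1}$. Then $e$ cannot precede $b_j$. So the ordered bases with this flag, which are distinct as sets, contain no broken circuit, and there are at most $N$ of them.

Now fix one order, and encode each flag by the basis $b_l=\min(F_l\setminus F_{l-1})$. Then $e$ cannot precede $b_l$, so this basis contains no broken circuit. Hence there are at most $d!\,N$ flags.
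\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
We work in rounds. Let $X'$ be the set of unlabeled points, of rank $r$. For each $l\le r$, choose a subspace $W_l$ attaining $\nu_l(X')$ and spread one unit of weight uniformly over $X'\setminus W_l$. The total weight is at most $d$. By Lemma~\ref{lem:cut}, after $O(r\log d)$ queries the set $X''$ of unlabeled points has weight at most $1/d$. Hence
\[
\nu_l(X'')\le|X''\setminus W_l|\le\nu_l(X')/d\qquad(l\le r).
\]
So the rank is at least $l$ in at most $1+\log_d\nu_l(X)$ rounds. By Lemma~\ref{lem:nbc}, the total cost is
\[
O(\log d)\sum_{l=1}^d\big(1+\log_d\nu_l(X)\big)\le O(d\log d+\log N).\qedhere
\]
\end{proof}

\section{Lower Bound}\label{sec:lower}
We prove Theorem~\ref{thm:lower}. A leaf of a shallow tree is a polytope with few facets, and most inputs reach leaves of large volume. We construct a cell that contains no polytope with both properties.

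Let $k$ be sufficiently large, let $200k\le m\le k^2$, and put
\[
Q=[-1,1]^k,\qquad w=k^{2/3},\qquad D=\big\lfloor\min\{m,k\log k\}/200\big\rfloor,\qquad f=D+2k.
\]
Let $\mathcal F$ be the family of polytopes in $Q$ with at most $f$ facets and volume at least $2^{-D-2}\vol(Q)$.

\begin{lemma}\label{lem:net}
There is $\mathcal F_0\subseteq\mathcal F$ with $|\mathcal F_0|\le k^{12fk}$ such that every member of $\mathcal F$ is within Hausdorff distance $k^{-1/2}$ of a member of $\mathcal F_0$.
\end{lemma}
\begin{proof}
By John's theorem~\cite{Matousek}, each member of $\mathcal F$ has the form $b+AU$, where $U$ contains the unit ball and lies in the ball of radius $k$. We can write $U=\{v:\ip{q_j}v\le1\text{ for }j\le f\}$ with $\norm{q_j}\le1$. The entries of $b$, $A$, and the $q_j$ lie in $[-1,1]$, and there are at most $2fk$ of them. Divide this parameter cube into at most $k^{12fk}$ boxes of side $\rho=k^{-5}$. Keep one member of $\mathcal F$ from each occupied box.

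Suppose that $b+AU$ and $b'+A'U'$ come from the same box, and let $v\in U$. Then $v'=v/(1+\rho k^2)$ lies in $U'$, and
\[
\norm{(b+Av)-(b'+A'v')}\le\rho\sqrt k+\rho k^2+k\cdot\rho k^3\le3/k\le k^{-1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hard}
There are distinct $a_1,\dots,a_m\in Q$ such that $P=\{h\in Q:|\ip{a_i}h|<w\text{ for all }i\}$ has volume at least $\frac34\vol(Q)$, and the closure of $P$ contains no member of $\mathcal F$.
\end{lemma}
\begin{proof}
For any $a_i\in Q$, Hoeffding's inequality shows that a uniform $h\in Q$ lies outside $P$ with probability at most $2m\exp(-k^{1/3}/2)\le1/4$.

Choose the $a_i$ independently and uniformly in $Q$. Suppose that the closure of $P$ contains a member of $\mathcal F$. Since $\norm{a_i}\le\sqrt k$, some $H\in\mathcal F_0$ satisfies $|\ip{a_i}h|\le w+1$ for all $i$ and all $h\in H$. That is, every $a_i$ lies in $(w+1)H_1^\circ$, where $H_1=\operatorname{conv}(H\cup-H)$ and $H_1^\circ$ is its polar.

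The Blaschke--Santal\'o inequality~\cite{Schneider} says that $\vol(H_1)\vol(H_1^\circ)$ is at most the squared volume of the unit ball, which is at most $(2\pi e/k)^k$. So for fixed $H$ and large $k$,
\[
\Pr\big[a_i\in(w+1)H_1^\circ\big]\le2^{D+2}\left(\frac{\pi e(w+1)}{2k}\right)^k\le k^{-k/4}.
\]
A union bound over $\mathcal F_0$ bounds the probability of failure by $k^{12fk-mk/4}$. This is less than $1$, because $48f\le0.24m+0.48m<m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
A set in general position has $N=2\sum_{j<d}\binom{n-1}j$ open cells. Choosing an input from a uniformly random cell shows that $\ED(T)\ge\log_3N$. We always have $N\ge2^{\min\{n,d\}}$, and $N\ge n^{(d-1)/2}$ when $n\ge d^2$. This proves the theorem when $n\ge d^2$, when $n\le400d$, and when $d$ is bounded.

In the remaining range, put $k=d-1$ and $m=\lfloor n/2\rfloor$. Let $X$ consist of the $2m$ vectors $(\pm a_i,w)$ from Lemma~\ref{lem:hard}, with one arbitrary extra vector if $n$ is odd. Use the input $(h,1)$, with $h$ uniform in $Q$. The $2m$ vectors all have label $+$ exactly when $h\in P$.

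Fix a correct deterministic tree. Each node has at most two children that are reached with positive probability. So at most $2^D$ leaves of depth at most $D$ are reached with positive probability. The closure of the set of $h\in Q$ reaching such a leaf is a polytope with at most $f$ facets. If this set meets $P$, then by correctness it lies in $P$. By Lemma~\ref{lem:hard}, its probability is then less than $2^{-D-2}$.

Thus the event that $h\in P$ and the tree stops within $D$ queries has probability at most $1/4$. Since $\Pr[h\in P]\ge3/4$, the tree makes at least $D/2$ queries in expectation. Averaging over the trees of $T$ gives $\ED(T)\ge D/2$. Finally, $D=\Omega(\min\{n,d\log n\})$ because $n<d^2$.
\end{proof}

\section{Binary Classifiers and Non-homogeneity}\label{sec:binary}
As in~\cite{HKLM}, we lift a point $x$ to $(x,1)$ and a halfspace to $(h,b)$. Membership queries cannot simulate a lifted query whose last coordinate is zero, so we first show that such queries can be avoided.

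\begin{lemma}\label{lem:affine}
The labels of $n\ge2$ points of $\R^d$ under an unknown halfspace can be found deterministically with $O(d\log n)$ binary membership queries.
\end{lemma}
\begin{proof}
If $n\le\max\{d,100\}$, query every point. Otherwise add at most $d$ points so that the lifted set spans $\R^{d+1}$, and use the tree of Proposition~\ref{prop:generic}.

Label queries have last coordinate $1$. Every other query belongs to a check, and has the form $\phi_1-a\phi_2$, where $\phi_2$ is the denominator of the quantity being checked. Some $\lambda_C$ has a positive coefficient in $\phi_2$, and $\lambda_C$ is given by a vector with nonzero last coordinate. We may therefore add a multiple of $\lambda_C$ to the query so that its last coordinate is nonzero and the added term is less than $\frac12\sigma\phi_2$ in absolute value on $K$. This does not affect what a passed or failed check establishes.

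So every query is a vector $(q,\alpha)$ with $\alpha\ne0$. The tree is finite. Hence for all small $\zeta>0$, the input $h^*=(h,b+\zeta)$ lies in $\Omega$, gives each point its correct binary label, and satisfies
\[
\sign\ip{(q,\alpha)}{h^*}=\sign(\alpha)\cdot\big(\text{the label of }q/\alpha\big)
\]
for every query. We can therefore run the tree on $h^*$ using membership queries.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:active}]
Symmetric differences of two halfspaces have VC-dimension $O(d)$. So with probability $1-\delta$, an unlabeled sample of size $O((d+\log(1/\delta))/\eps^2)$ estimates the measure of each of them to within $\eps/2$~\cite{LLS}. Choose an $\eps/2$-net of this sample for the same ranges, of size $O((d/\eps)\log(1/\eps))$. Label the net by Lemma~\ref{lem:affine}, using $O(d\log(d/\eps))$ queries, and output any consistent halfspace. Its symmetric difference with the target misses the net. It therefore has empirical measure at most $\eps/2$ and true measure at most $\eps$.
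\end{proof}

\end{document}
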